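# Large order asymptotics of the $\phi^4$ perturbation series in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lipatov's formula for the high order coefficients of the renormalized perturbation series of the massive $\phi^4$ field on $\mathbb R^2$ and $\mathbb R^3$. Earlier rigorous work determined the exponential rate in this formula. We also obtain the power of the order and the constant, for the pressure, all connected Schwinger functions and the Callan–Symanzik function. This confirms the predictions made by Brézin and Parisi in 1978. The $n$th coefficient is compared with the $n$th moment of a Wiener polynomial whose cutoffs depend on $n$. The moment is evaluated by Laplace's method around a manifold of instantons, localized by means of Wick powers.

## 1. Introduction

The growth of perturbation series is a classical subject of quantum field theory, and its literature is very large. We treat one question from it: the size of the $n$th coefficient for the massive $\phi^4$ field on $\mathbb R^d$, $d\le3$. Borel summability and the four-dimensional theory are left aside.

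Let $\sum_nS_ng^n$ be the renormalized series for the pressure. Lipatov [Li] and Brézin, Le Guillou and Zinn-Justin [BLZ] proposed that high orders are governed by an instanton. For $d=2,3$ the computation was carried out by Brézin and Parisi [BP]; see [MPR] for a recent account. It predicts
$$S_n\sim K_d\,(-A)^{-n}\,\Gamma(n+d/2)\qquad\text{as }n\to\infty,\tag{1.1}$$
where $A$ is the action of the instanton and $K_d$ involves a renormalized determinant. Formulas of this type are an input to the field-theoretic computation of critical exponents [LZ]. Their derivation is formal, since it applies the saddle point method to a divergent functional integral.

For $d=1$, (1.1) is the formula of Bender and Wu [BW] for the anharmonic oscillator, which Harrell and Simon [HS] proved by methods for ordinary differential equations. Much less is known for fields. Spencer [Sp] found the limit of $|S_n/n!|^{1/n}$ on a lattice, and Breen [Br] found it on $\mathbb R^2$. On $\mathbb R^3$, Magnen and Rivasseau [MR] showed that the Borel transform has radius of convergence $A$, and Feldman and Rivasseau [FR] showed that it is singular at $-A$. As far as we know, these are still the best results. They leave a factor $e^{o(n)}$ undetermined.

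Our result has three features.

1. It concerns the continuum theory in infinite volume, including $d=3$.
2. It is an asymptotic equivalence with the explicit constant.
3. It covers all connected Schwinger functions and the Callan–Symanzik function.

The papers [MR, FR] have the first feature and [HS] has the second.

The central idea comes from the work of Inahama and Taniguchi [IT] on hypoelliptic heat kernels at the cut locus, which builds on Takanobu and Watanabe [TW]. They evaluate a Wiener integral whose minimizers form a manifold, in three steps. A large deviation upper bound removes everything outside a small neighborhood of the manifold. A local identity then separates the directions along the manifold. Finally, the Taylor remainder is exponentially integrable, because the neighborhood controls the iterated integrals of the noise as well as the noise itself.

We follow this scheme, with the translates of the instanton as the manifold and Wick powers in place of iterated integrals. Our Lemmas 6.1, 3.5 and 5.2 correspond to Lemmas 7.1, 4.6 and 5.3 of [IT]. A similar localization was used for singular stochastic PDEs in [FK].

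Two further difficulties arise. First, $S_n$ is a renormalized cumulant in infinite volume, not a moment. As in [Sp, Br, MR], we use cutoffs that depend on $n$ and the positivity of Feynman amplitudes, but we must now do so with relative error $o(1)$. Second, the third and fourth Wick powers have no limit when $d=3$, so no fixed space can play the role of the rough path space. We resolve both by taking a momentum cutoff of size $n^{3/2}$ when $d=3$. It is large enough for a crude bound on the diagrams above the cutoff to suffice. It is small enough for Latała's moment inequality to control the Wick powers.

The paper is organized as follows. Section 2 contains the setting and the results. Section 3 collects facts on diagrams, Wiener chaos and the manifold of instantons. In Section 4 we expand the interaction near an instanton, and in Section 5 we prove exponential integrability. Section 6 gives the asymptotics of high moments. The two theorems are proved in Sections 7 and 8.

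## 2. Setting and main results

### 2.1 Setting: The perturbation series

Let $d\in\{1,2,3\}$ and let $C$ be the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^d$. The model is the Gaussian field with covariance $C$, weighted by
$$\exp\Big(-\frac g4\int:\!\phi^4\!:\;-\;3g^2\Big(\int C^3+\theta\Big)\int:\!\phi^2\!:\Big).\tag{2.1}$$
The number $\theta\in\mathbb R$ is arbitrary and fixed. The choice $\theta=0$ is subtraction at zero momentum, as in [MPR]. For $d\le2$, the choice $\theta=-\int C^3$ is plain Wick ordering. For $d=3$ the integral $\int C^3$ diverges, and (2.1) is read order by order in the usual way, which we recall.

Fix an even integer $s\ge0$. Take $a$ four-valent, $b$ two-valent and $s$ one-valent vertices, with all vertices and half-lines labelled. The one-valent vertices and their lines are called *external*. A *diagram of type $(a,b)$* is a pairing of the half-lines in which no line joins a vertex to itself. It is *reduced* if it is connected and no two vertices are joined by more than two lines.

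Two four-valent vertices can be joined by a triple line in 96 ways, and distinct triple lines share no vertex. Such a pair therefore acts as a two-valent vertex with kernel $48(g/4)^2C^3=3g^2C^3$. Together with the counterterm, it turns an adjacent line $C$ into
$$D(x)=\int C(y)^3\{C(x-y)-C(x)\}\,dy-\theta C(x).$$

In a reduced diagram the two-valent vertices form chains. Orient each chain; when $a\ge1$, orient those that meet an external vertex away from it. Put $D$ on the line following each two-valent vertex, and $C$ on all other lines.

Let $k=(k_1,\dots,k_s)\in(\mathbb R^d)^s$ with $\sum k_j=0$, and let $y_j$ be the positions of the external vertices. The amplitude $\mathrm{Amp}(\mathcal G;k)$ is the integral of the product of the lines and of $\exp(-\mathrm i\sum k_j\cdot y_j)$, over the positions of all vertices but one. It does not depend on the orientations. Set
$$S_n^{(s)}(k)=\Big(-\frac14\Big)^n\sum_{a+2b=n}\frac{48^b}{a!\,b!}\ \sum_{\mathcal G\text{ reduced of type }(a,b)}\mathrm{Amp}(\mathcal G;k).\tag{2.2}$$
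For $s\ge2$, the series $S^{(s)}=\sum_nS^{(s)}_ng^n$ is the connected $s$-point Schwinger function in momentum space. For $s=0$ and $n\ge4$, (2.2) is the coefficient $S_n$ of the pressure. All these integrals converge absolutely (Subsection 3.1).

### 2.2 Setting: The instanton

We use three known facts.

**(Q1)** The equation $-\Delta Q+Q=Q^3$ has a unique positive radial solution $Q\in H^1(\mathbb R^d)$ [Kw]. It is smooth, and it and all its derivatives are $O(e^{-|x|/2})$. Put $I_p=\int Q^p$ and $A=I_4/4$.

**(Q2)** If $\|f\|_{H^1}=1$, then $\int f^4\le1/I_4$, with equality exactly for the normalized translates of $\pm Q$. Along any maximizing sequence, the $H^1$-distance to this set tends to zero [Lio, Kw].

**(Q3)** The operator $1-\Delta-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q,\dots,\partial_dQ$ [We, CGNT].

Consider the nonnegative Hilbert–Schmidt operator with kernel $3Q(x)C(x-y)Q(y)$. By (Q3) and the Birman–Schwinger principle, its eigenvalues are $3$ (once), $1$ ($d$ times), and $1>\mu_1\ge\mu_2\ge\cdots$. Define
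$$\Omega=2e^{3+d}\prod_j(1-\mu_j)e^{\mu_j},\qquad\gamma=\frac{\|\partial_1Q\|_{H^1}^2}A=\frac{I_6-I_4}{dA},\qquad K_d=\frac1\pi\Big(\frac\gamma{2\pi}\Big)^{d/2}\Omega^{-1/2}.$$
We write $\hat Q(k)=\int e^{-\mathrm ik\cdot x}Q(x)\,dx$.

### 2.3 Main results

**Theorem 2.1.** *Let $d\in\{1,2,3\}$ and $\theta\in\mathbb R$, and let $s\ge0$ be even. Then*
$$S_n^{(s)}(k)=K_d\,(-A)^{-n}\,\Gamma\Big(n+\frac{d+s}2\Big)\Big\{A^{-s/2}\prod_{j=1}^s\hat Q(k_j)+o(1)\Big\}\qquad\text{as }n\to\infty,$$
*uniformly for $k$ in bounded sets. In particular, (1.1) holds.*

For the second result, define formal series $\chi$ and $\mathfrak m$ in $g$, with constant term 1, by
$$S^{(2)}(k,-k)=\chi\{1-|k|^2/\mathfrak m^2+O(|k|^4)\}.$$
The dimensionless bare coupling, the renormalized coupling and the Callan–Symanzik function are
$$\hat g=g\,\mathfrak m^{d-4},\qquad g_R=-\frac{\mathfrak m^dS^{(4)}(0)}{6\chi^2},\qquad\beta=-(4-d)\,\hat g\,\frac{dg_R}{d\hat g}=\sum_n\beta_ng_R^n.$$
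Put $B=\int C^2$. The diagrams of lowest order give $g_R=g-9Bg^2+\cdots$.

**Theorem 2.2.** *As $n\to\infty$,*
$$\beta_n\sim\frac{(4-d)K_dI_1^4}{6A^2}\,e^{-9AB}\,(-A)^{-n}\,\Gamma\Big(n+3+\frac d2\Big).$$

**Remark 2.3.** The constant $K_d$ is the one predicted in [MPR, (53) and (56)]. The relative error is predicted there to be $O(1/n)$; we prove only that it is $o(1)$. Fields with several components are not treated.

**Example 2.4.** For $d=1$ we have $Q=\sqrt2/\cosh x$ and $A=4/3$, and the eigenvalues are $6/(j(j+1))$, $j\ge1$. Hence $\Omega=e^6/5$ and $K_1=e^{-3}(6/\pi^3)^{1/2}$. This is the Bender–Wu constant, the factor $e^{-3}$ being due to Wick ordering.

**Example 2.5.** For $d=3$, rescale the coupling so that $\beta=-g_R+g_R^2+\cdots$. Theorem 2.2 then reads $\beta_n\sim c\,(-a)^nn^{7/2}\,n!$ with $a=32\pi/(9I_4)$. The numerical values in [MPR] give $a\approx0.147774$ and $c\approx0.03996$.

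## 3. Preliminaries

From now on $n$ is large, and all limits are taken as $n\to\infty$. The letter $c$ denotes positive constants independent of $n$, which may change from line to line. We write $|\cdot|_p$ for $L^p$-norms in space and $\|\cdot\|_p$ for $L^p$-norms of random variables.

### 3.1 Preliminaries on diagrams

The kernel $C$ is radial and decreasing, and $|\nabla\log C(x)|\le c(1+1/|x|)$. For $|x|\ge1$ it lies between $c^{-1}|x|^{-1}e^{-|x|}$ and $ce^{-|x|}$. For $|x|\le1$ we have $C(x)\le c|x|^{-d/3}$ and $\int_{|z|\le|x|}C\le c|x|^dC(x)$.

**Lemma 3.1.** $|D(x)|\le c\,(1+\log_+(1/|x|))\,C(x)$.

*Proof.* Put $\alpha=(|x|\wedge1)/2$. For $|y|\le\alpha$ we have $|C(x-y)-C(x)|\le cC(x)|y|/\alpha$, so this region contributes at most $cC(x)$. Also $\int_{|y|>\alpha}C^3\le c\log(1/\alpha)$. It remains to bound $\int_{|y|>\alpha}C(y)^3C(x-y)\,dy$.

Let $|x|\le1$. Where $|x-y|\ge|x|$, use $C(x-y)\le C(x)$. The rest is at most $c|x|^{-d}\int_{|z|\le|x|}C\le cC(x)$.

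Let $|x|>1$. On $|y|>1/2$ we have $C^3\le cC'$, where $C'$ is the kernel of $(4-\Delta)^{-1}$. The resolvent identity gives $C'*C\le C/3$. ∎

Bounds of the following kind go back to [FMRS]. Our proof is an instance of the generalized Hölder inequality for graphs; compare [AB].

**Lemma 3.2.** *Consider a connected graph with $v$ vertices of degree at most 4, without loops, in which no two vertices are joined by more than two lines. Suppose that it is not the triangle with all sides doubled. Then, for every even function $F\ge0$ on $\mathbb R^d$,*
$$\int\prod_{\text{lines }ij}F(x_i-x_j)\,dx_2\cdots dx_v\le\Big(\int F\vee F^{8/3}\Big)^{v-1}.$$

*Proof.* Two vertices span at most 2 lines, three vertices at most 5, and $m\ge4$ vertices at most $2m$. If every line is replaced by three parallel copies, any $m$ vertices therefore span at most $8(m-1)$ lines. By Nash-Williams' theorem [NW], a multigraph with this property is a union of eight forests.

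Extend these forests to spanning trees of the original graph. Each line lies in $t$ of the trees, where $3\le t\le8$, and $F\le(F\vee F^{8/3})^{t/8}$ for such $t$. Apply Hölder's inequality with eight equal exponents and integrate along each tree. ∎

A diagram of type $(a,b)$ with $a+2b=n$ has $l=2a+b+s/2$ lines. There are at most $(2l)^l$ such diagrams, and $a!\,b!\ge(n/4e)^{a+b}$. So the two lemmas give
$$\frac1{a!\,b!}\sum_{\mathcal G\text{ reduced of type }(a,b)}|\mathrm{Amp}(\mathcal G;k)|\le c^nn^a.\tag{3.1}$$
This remains true if each line is replaced by its absolute value times $e^{|x|/2}$.

Let $\mathbb T=(\mathbb R/L\mathbb Z)^d$, and let $F^{\rm per}$ denote the periodization of $F$. For a connected graph whose lines carry kernels $F_e\ge0$,
$$\int_{(\mathbb R^d)^{v-1}}\prod_eF_e\le L^{-d}\int_{\mathbb T^v}\prod_eF_e^{\rm per}.\tag{3.2}$$
To see this, unfold the right side along a spanning tree and use $F_e^{\rm per}\ge F_e$ on the remaining lines.

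### 3.2 The regularized field

We fix the parameters
$$\varepsilon=n^{-1/2},\qquad M=n^{3/2},\qquad r=M^{-3/d},\qquad L=\lceil(\log n)^2\rceil,\qquad R=n^{1/10}.$$

Let $\rho\ge0$ be a fixed smooth radial bump, rescaled to have support in $\{|x|\le r/2\}$ and normalized by $\int\rho(x)e^{x_1}dx=1$. Then $1-cr^2\le\int\rho\le1$. Put $C_r=\rho*\rho*C$, so that $C_r\le cM$.

Let $\kappa(t)$ be the mean of $e^{x_1}$ over $\{|x|=t\}$; it increases with $t$. By the mean value property for $1-\Delta$, the mean of $C$ over the sphere of radius $t$ about $x$ is $\kappa(t\wedge|x|)\,C(t\vee|x|)$. Hence $C_r\le C$, with equality for $|x|>r$. With Lemma 3.1 this gives
$$0\le C-C_r\le H,\qquad|D|\le c\log n\,(C_r+H),\tag{3.3}$$
where
$$H(x)=cMH_0(x/r),\qquad H_0(y)=|y|^{-d/3}\big(1+\log(1/|y|)\big)\mathbf 1_{|y|\le1}.$$
Note that $H_0^{8/3}$ is integrable.

Let $w$ be the Gaussian field with Cameron–Martin space $\mathcal H=H^1(\mathbb T)$, whose norm is given by $\|x\|^2=\int(|\nabla x|^2+x^2)$. The Sobolev inequality $|x|_p\le c\|x\|$, $2\le p\le6$, holds uniformly in $L$. The smooth field $\phi=\rho*w$ has covariance $G=C_r^{\rm per}$, and
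$$0<G\le cM,\qquad\int_{\mathbb T}G\le1,\qquad\int_{\mathbb T}G^2\le c,\qquad\int_{\mathbb T}G^3\le c\log n.\tag{3.4}$$
Wick powers of $\phi$ are taken with respect to $G$. Set
$$V=\int_{\mathbb T}:\!\phi^4\!:,\qquad\Phi=\int_{\mathbb T}\phi.$$
Then $\|\Phi\|_p\le(pL^d)^{1/2}$.

Let $\Pi$ be the projection onto the space $\mathcal E\subset\mathcal H$ of real trigonometric polynomials with frequencies of modulus at most $R$. Its dimension satisfies $N\le c(RL)^d=o(n)$.

### 3.3 Preliminaries on Wiener chaos

Let $T\in\mathcal H^{\otimes q}$ be symmetric, with multiple Wiener integral $\mathbf I_q(T)$. For a partition $\mathcal P$ of $\{1,\dots,q\}$, let $\|T\|_{\mathcal P}$ be the supremum of $\langle T,\bigotimes_{P\in\mathcal P}f_P\rangle$ over unit vectors $f_P\in\mathcal H^{\otimes P}$. Refining $\mathcal P$ does not increase this norm. Latała's inequality ([La]; for this form see [AW, Theorem 1.3]) states that
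$$\|\mathbf I_q(T)\|_p\le c_q\sum_{\mathcal P}p^{|\mathcal P|/2}\|T\|_{\mathcal P}\qquad(p\ge2).\tag{3.5}$$
The constant depends only on $q$, so the inequality passes from finite dimensions to $\mathcal H$.

**Lemma 3.3.** *Let $q\in\{2,3,4\}$, $|f|_\infty\le c$ and $X=\int_{\mathbb T}f:\!\phi^q\!:$. Put $a_2=a_3=n^{1/10}$ and $a_4=n^{4/5}$. Then*

(i) *$\|X\|_p\le c\,(a_q\sqrt p+p^{q/2})$ for all $p\ge2$;*

(ii) *$\varepsilon^q\,\big\|X-\int f\,(\Pi w)^q\big\|_{2n}\to0$.*

*Proof.* Write $\phi(x)=\langle e_x,w\rangle$. Then $X=\mathbf I_q(T)$ with $T=\int f(x)e_x^{\otimes q}dx$. Define $m_i:\mathcal H^{\otimes i}\to L^2(\mathbb T)$ by $m_iF(x)=\langle e_x^{\otimes i},F\rangle$. The operator $m_im_i^*$ is convolution with $G^i$, so $\|m_i\|^2\le\int G^i$.

For the partition with one block, $\|T\|_{\mathcal P}^2\le cL^d\int G^q\le ca_q^2$ by (3.4). For two blocks of sizes $i$ and $q-i$, we have $\|T\|_{\mathcal P}\le c\|m_i\|\|m_{q-i}\|$. This is at most $c\sqrt{\log n}$ for sizes 3 and 1, and at most $c$ when both sizes are at most 2. Every other partition refines one of the latter kind. Since $p\sqrt{\log n}\le p^2+\log n$, (i) follows from (3.5).

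The tensor $T'=T-\Pi^{\otimes q}T$ satisfies the same bounds, and the last one improves. Indeed, let $G_R$ be the covariance of $\Pi\phi$. Then $\|m_i(1-\Pi^{\otimes i})\|^2$ is the norm of convolution with $G^i-G_R^i$. This is at most $R^{-2}$ for $i=1$, and at most $2|G|_2|G-G_R|_2\le cR^{-1/2}$ for $i=2$. Hence $\|T'\|_{\mathcal P}\le cR^{-1/4}$ for two blocks of size at most 2. Now (3.5) gives $\varepsilon^q\|\mathbf I_q(T')\|_{2n}\to0$.

Finally, $\mathbf I_q(\Pi^{\otimes q}T)=\int f:\!(\Pi\phi)^q\!:$, with Wick constant $G_R(0)\le cR$. Put $x=\varepsilon\Pi w$. We have $\varepsilon^2RL^d\to0$ and $\|\rho*x-x\|\le crR\|x\|$. By Sobolev's inequality,
$$\Big|\varepsilon^q\,\mathbf I_q(\Pi^{\otimes q}T)-\int fx^q\Big|\le o(1)\,(1+\|x\|^4).$$
The $L^{8n}$-norm of $\|x\|$ is bounded, because $N\le n$. This proves (ii). ∎

### 3.4 Basic geometry of the manifold of instantons

Put
$$\mathcal F(x)=e^{-\|x\|^2/2}\int x^4,\qquad u=Q/\sqrt A,\qquad\sigma=\frac4{e^2A}.$$
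Then $\|u\|_{H^1}^2=4$, $\int u^4=4/A$ and $(1-\Delta)u=Au^3$. By (Q2), the maximum of $\mathcal F$ on $H^1(\mathbb R^d)$ is $\sigma$, and maximizing sequences approach the set of translates of $\pm u$.

On the torus set
$$h=\Pi u^{\rm per},\qquad\mathcal K=\{\pm h(\cdot-z):z\in\mathbb T\}\subset\mathcal E.$$
By (Q1) and the choice of $L$ and $R$, for every multi-index $\alpha$ and every $m$,
$$\partial^\alpha(h-u)=O(n^{-m})\quad\text{uniformly on }[-L/2,L/2]^d.\tag{3.6}$$
By symmetry, $h,\partial_1h,\dots,\partial_dh$ are orthogonal in $\mathcal H$, and $\gamma_n:=\|\partial_ih\|^2$ does not depend on $i$. Also $\gamma_n\to\gamma$.

**Lemma 3.4.** *If $x_n\in\mathcal H$ and $\liminf\mathcal F(x_n)\ge\sigma$, then $\mathcal F(x_n)\to\sigma$ and $\operatorname{dist}(x_n,\mathcal K)\to0$. The same holds along subsequences.*

*Proof.* By Sobolev's inequality, $\|x_n\|$ is bounded. Averaging over translations, we may assume that the integral of $|\nabla x_n|^2+x_n^2$ over the unit boundary layer of the cube $[-L/2,L/2]^d$ is $O(1/L)$. Cutting $x_n$ off in this layer changes it by $o(1)$ in $\mathcal H$, and produces a maximizing sequence $\tilde x_n$ in $H^1(\mathbb R^d)$.

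Hence $\mathcal F(x_n)\to\sigma$, and $\tilde x_n\mp u(\cdot-z_n)\to0$ for suitable signs and points $z_n$. Since $\tilde x_n$ vanishes outside the cube and $u>0$, the distance from $z_n$ to the complement of the cube tends to infinity. Therefore $\|x_n\mp h(\cdot-z_n)\|\to0$. ∎

Let $\mathcal U_\delta$ be the open $\delta$-neighborhood of $\mathcal K$ in $\mathcal E$. Let $w^\perp$ be $w$ with its components along $\partial_1h,\dots,\partial_dh$ removed, and put
$$v=\varepsilon\Pi w^\perp,\qquad\xi=\langle h,w\rangle,\qquad J(v)=\det\big(\delta_{ij}-\gamma_n^{-1}\langle\partial_i\partial_jh,v\rangle\big).$$

**Lemma 3.5.** *There is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and large $n$. If $F(w)$ is a continuous integrable function of $\phi$, invariant under translations and under $w\mapsto-w$, then*
$$\mathbb E[F;\ \varepsilon\Pi w\in\mathcal U_\delta]=2L^d\Big(\frac{\gamma_nn}{2\pi}\Big)^{d/2}e^{-n\|h\|^2/2}\;\mathbb E\big[F(h/\varepsilon+w^\perp)\,e^{-\xi/\varepsilon}J(v);\ \|v\|<\delta\big].$$

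*Proof.* Consider the map $(\pm,z,y)\mapsto\pm(h+y)(\cdot-z)$, where $y\in\mathcal E$ is orthogonal to all $\partial_ih$ and $\|y\|<\delta$. Taking a nearest point of $\mathcal K$ shows that its image is $\mathcal U_\delta$.

To prove injectivity, suppose $h+y=\pm(h+y')(\cdot-z)$ with $z$ in the cube. Then $\|h\mp h(\cdot-z)\|<2\delta$. Uniformly in $z$,
$$\langle h,h(\cdot-z)\rangle=\langle u,u(\cdot-z)\rangle_{H^1}+o(1).$$
The function on the right equals $A\int u^3u(\cdot-z)$. It is positive, less than 4 for $z\ne0$, and vanishes at infinity. So the sign is $+$, and $|z|$ is as small as we wish if $\delta_0$ is small.

The function $z'\mapsto\langle h(\cdot-z'),h+y\rangle$ has critical points at $0$ and at $z$. Its Hessian is $-\gamma_n\mathrm{Id}+O(|z'|+\delta)$. Hence $z=0$.

The Jacobian of the map is $\gamma_n^{d/2}J(y)$, which is positive for small $\delta_0$. Change variables in the Gaussian integral over $\mathcal E$ and expand $\|h+y\|^2$. Since the law of $(1-\Pi)w$ is invariant under translations and sign change, the formula follows. ∎

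For polynomials $P$ of bounded degree on $\mathbb R^d$, $|P(0)|$ is at most a constant times the Gaussian mean of $|P|$. Hence, for Wiener polynomials $F$ of bounded degree,
$$\|F(w^\perp)\|_p\le c\,\|F(w)\|_p\qquad(p\ge1),\tag{3.7}$$
with $c$ independent of $p$. In particular, Lemma 3.3 also holds at $w^\perp$.

## 4. Some computations near the instanton

Let $\bar h=\rho*h$ and $X_q=\int\bar h^{4-q}:\!\phi^q\!:$ for $0\le q\le4$. The binomial formula for Wick powers gives
$$\varepsilon^4V(h/\varepsilon+w)=X_0+4\varepsilon X_1+6\varepsilon^2X_2+4\varepsilon^3X_3+\varepsilon^4X_4=:X_0(1+Y).\tag{4.1}$$
Convolution with $\rho$ changes a function with bounded $C^2$-norm by $O(r^2)=O(n^{-3})$. By (3.6) and the equation for $u$,
$$\|h\|^2=4+O(n^{-2}),\qquad X_0=\frac4A+O(n^{-2}),\qquad\frac{4X_1}{X_0}=\xi+\langle h',w\rangle,\tag{4.2}$$
where $h'\in\mathcal H$ and $\|h'\|=O(n^{-2})$.

Next, $6X_2/X_0=\frac12\mathbf I_2(\mathsf K)$, where $\mathsf K\ge0$ is the operator on $\mathcal H$ with
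$$\langle x,\mathsf Kx\rangle=\frac{12}{X_0}\int\bar h^2(\rho*x)^2.$$
Let $P_0$ and $P_1$ be the projections onto the spans of $h$ and of the $\partial_ih$, and let $P_2=1-P_0-P_1$. Put $\mathsf K_0=3P_0+P_1+P_2\mathsf KP_2$.

**Lemma 4.1.** *We have $\|\mathsf K-\mathsf K_0\|_{HS}\to0$. The ordered eigenvalues $(\mu_{j,n})_j$ of $P_2\mathsf KP_2$ converge in $\ell^2$ to $(\mu_j)_j$.*

*Proof.* The equation for $u$ and its derivatives give $\|\mathsf Kh-3h\|\to0$ and $\|\mathsf K\partial_ih-\partial_ih\|\to0$. This proves the first claim.

The nonzero eigenvalues of $\mathsf K$ are those of the kernel $(12/X_0)\bar h(x)G(x-y)\bar h(y)$ on the cube $[-L/2,L/2]^d$. Extended by zero, this kernel converges in $L^2(\mathbb R^{2d})$ to $3Q(x)C(x-y)Q(y)$. To check this, note that the $L^2$-norm of $f(x)F(x-y)f'(y)$ is at most $|f|_4|F|_2|f'|_4$. So we may restrict $x$ and $y$ to $[-L/4,L/4]^d$, where $G(x-y)=C_r(x-y)+O(e^{-L/2})$. It then suffices that $\bar h\to u$ in $L^4$ and $C_r\to C$ in $L^2$.

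By the Hoffman–Wielandt inequality, the ordered eigenvalues of $\mathsf K$, and hence those of $\mathsf K_0$, converge in $\ell^2$ to $(3,1,\dots,1,\mu_1,\mu_2,\dots)$. Since $\mu_1<1$, the second claim follows. ∎

From now on $Y$ and the $X_q$ are evaluated at $w^\perp$. With independent standard normal variables $\zeta_0,\zeta_1,\dots$, we have $\xi=\|h\|\zeta_0$ and
$$Y=\varepsilon\xi+\varepsilon^2(\mathcal Q+\mathcal R),\tag{4.3}$$
where
$$\mathcal Q=\frac32(\zeta_0^2-1)-\frac d2+\frac12\sum_{j\ge1}\mu_{j,n}(\zeta_j^2-1),$$
$$\mathcal R=\frac{\langle h',w^\perp\rangle}\varepsilon+\frac12\mathbf I_2(\mathsf K-\mathsf K_0)(w^\perp)+\frac{4\varepsilon X_3+\varepsilon^2X_4}{X_0}.$$
Since $\varepsilon a_3\to0$ and $\varepsilon^2a_4\to0$, we have $\mathcal R\to0$ in $L^2$. By Lemma 4.1,
$$\mathbb E\,e^{\mathcal Q-\xi^2/2}=e^{-(3+d)/2}(\|h\|^2-2)^{-1/2}\prod_j\{(1-\mu_{j,n})e^{\mu_{j,n}}\}^{-1/2}\longrightarrow\Omega^{-1/2}.\tag{4.4}$$

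## 5. Exponential integrability lemmas

The event on which the noise and its Wick powers are small is
$$\mathcal A=\big\{\|v\|<\delta,\ \ \varepsilon|\langle h',w^\perp\rangle|\le\delta,\ \ \varepsilon^q|X_q|\le\delta\ \ (q=2,3,4)\big\}.$$
In this section $c$ does not depend on $\delta$.

**Lemma 5.1.** *For all small $\delta>0$, we have $\mathbb P(\mathcal A)\to1$ and $\mathbb P(\{\|v\|<\delta\}\setminus\mathcal A)^{1/n}\to0$.*

*Proof.* If $\|v\|<\delta$, then $|\int\bar h^{4-q}v^q|\le c\delta^2\le\delta/2$ for $q=2,3,4$. The second claim now follows from Lemma 3.3 (ii), (4.2) and Markov's inequality with exponent $n$. The first follows from the second, since $\mathbb E\|v\|^2\le N/n\to0$. ∎

**Lemma 5.2.** *There is $p_0>1$ such that, for all small $\delta>0$, both $e^{\mathcal Q-\xi^2/2}$ and*
$$\Psi=(1+Y)^ne^{-\xi/\varepsilon}\mathbf 1_{\mathcal A}$$
*are bounded in $L^{p_0}$ as $n\to\infty$. Their difference tends to zero in probability.*

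*Proof.* On $\mathcal A$ we have $\varepsilon|\xi|=|\langle h,v\rangle|\le3\delta$ and $|Y|\le c\delta$. Hence $\log(1+Y)\le Y-\frac25Y^2$. By (4.3), $nY^2\ge\xi^2-6\delta|\mathcal Q+\mathcal R|$. Therefore
$$\Psi\le\exp\big(\mathcal Q-\tfrac25\xi^2\big)\,e^Z,\qquad Z=3\delta|\mathcal Q|+2|\mathcal R|\mathbf 1_{\mathcal A}.$$
Since $\frac25\|h\|^2>\frac32$, the first factor is at most $\exp(\frac12\sum_j\mu_{j,n}(\zeta_j^2-1))$. By Lemma 4.1 this is bounded in $L^p$ for each $p<1/\mu_1$.

We claim that, for large $n$,
$$\|Z\|_p\le c\,\delta^{1/4}p\qquad\text{for all }p\ge2.\tag{5.1}$$
By hypercontractivity, $\|\mathcal Q\|_p\le cp$, and the first two terms of $\mathcal R$ have norm $o(1)p$. Let $q\in\{3,4\}$. If $p\ge\sqrt\delta\,n$, then $\varepsilon^{q-2}|X_q|\le\delta n\le\sqrt\delta\,p$ on $\mathcal A$. If $p\le\sqrt\delta\,n$, Lemma 3.3 (i) gives
$$\varepsilon^{q-2}\|X_q\|_p\le c\,\varepsilon^{q-2}a_q\sqrt p+c\,p\,(p/n)^{(q-2)/2}\le(o(1)+c\delta^{1/4})\,p.$$
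This proves (5.1).

By the exponential series, $e^Z$ is bounded in any prescribed $L^p$ once $\delta$ is small. Hölder's inequality gives the first assertion. The second follows from (4.3), Lemma 5.1 and the Taylor expansion of $\log(1+Y)$. ∎

## 6. Asymptotics of high moments

We begin with the large deviation upper bound.

**Lemma 6.1.** (i) *For each $\eta>0$, $\|V\|_{p+1}\le(\sigma+o(1))p^2$ uniformly in $\eta n\le p\le n$.*

(ii) *For each $\delta>0$ there is $\sigma'<\sigma$ such that $\|V\mathbf 1_{\{\varepsilon\Pi w\notin\mathcal U_\delta\}}\|_{n+1}\le\sigma'n^2$ for large $n$.*

*Proof.* Put $x=p^{-1/2}\Pi w$, with $p=n$ in case (ii). By Lemma 3.3 (ii), replacing $V$ by $p^2\int x^4$ changes the norms by $o(n^2)$.

Suppose that $\mathcal F\le\sigma_1$ on a Borel set $\mathcal B\subset\mathcal E$, and let $0<\alpha<1$. Everywhere on $\mathcal E$ we have $\int x^4\le ce^{\|x\|^2/8}$. So, for $x\in\mathcal B$ and $\alpha p\ge1$,
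$$\Big(\int x^4\Big)^{p+1}\le\sigma_1^{(1-\alpha)p}\,c^{\alpha p+1}\exp\Big(\big(1-\tfrac\alpha2\big)\frac{p\|x\|^2}2\Big).$$
The exponential has expectation $(\alpha/2)^{-N/2}=e^{o(n)}$. Letting $\alpha\to0$ after $n\to\infty$, we obtain $\|\mathbf 1_{\mathcal B}(x)\int x^4\|_{p+1}\le\sigma_1+o(1)$.

By Lemma 3.4 we may take any $\sigma_1>\sigma$ when $\mathcal B=\mathcal E$, and some $\sigma_1<\sigma$ when $\mathcal B=\mathcal E\setminus\mathcal U_\delta$. ∎

Define
$$\mathcal Z_n=2L^d\Big(\frac{\gamma n}{2\pi}\Big)^{d/2}\Omega^{-1/2}(\sigma n^2)^n.$$

**Proposition 6.2.** *Fix an integer $i\ge0$. Let $F_n(w)$ be continuous polynomials in $\phi$ of bounded degree, invariant under translations and sign change, with $\|F_n\|_2\le n^c$. Suppose that $\|F_n(h/\varepsilon+w)-\omega_n\|_2\to0$ for a bounded sequence $\omega_n\in\mathbb C$. Then*
$$\mathbb E[V^{n-i}F_n]=(4n^2/A)^{-i}\,\mathcal Z_n\,(\omega_n+o(1)).$$
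*Moreover, $\mathbb E|V|^n\sim\mathcal Z_n$.*

*Proof.* Fix $\delta$ small enough for Lemmas 3.5, 5.1 and 5.2. By hypercontractivity, $\|F_n\|_{n+1}\le n^c$. By Hölder's inequality and Lemma 6.1 (ii), the event $\varepsilon\Pi w\notin\mathcal U_\delta$ contributes at most $n^c(\sigma'n^2)^n$. This is negligible.

On the complementary event we use Lemma 3.5, (4.1) and (4.2). It remains to show that
$$\mathbb E\big[(1+Y)^{n-i}e^{-\xi/\varepsilon}F_n(h/\varepsilon+w^\perp)J(v);\ \|v\|<\delta\big]=\omega_n\Omega^{-1/2}+o(1).$$
By hypercontractivity and (3.7), $F_n(h/\varepsilon+w^\perp)-\omega_n\to0$ in every $L^p$. By Lemma 3.3 (i), $\|1+Y\|_{4n}\le c$. Also $\|e^{-\xi/\varepsilon}\|_4\le c^n$, and $J(v)$ is bounded for $\|v\|<\delta$. Hence Hölder's inequality and Lemma 5.1 allow us to restrict to $\mathcal A$.

On $\mathcal A$, the factor $(1+Y)^{-i}J(v)$ is bounded and tends to 1 in probability. Lemma 5.2 and (4.4) now give the claim. Since $1+Y>0$ on $\mathcal A$, the same proof applies to $|V|^n$. ∎

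Let $\hat\phi(k)=\int_{\mathbb T}e^{-\mathrm ik\cdot x}\phi(x)dx$. For bounded $k_j\in(2\pi/L)\mathbb Z^d$ with $\sum k_j=0$, the proposition applies to $F_n=\prod_j\varepsilon\hat\phi(k_j)$ and gives
$$\mathbb E\Big[V^n\prod_{j=1}^s\hat\phi(k_j)\Big]=n^{s/2}\mathcal Z_n\Big\{A^{-s/2}\prod_{j=1}^s\hat Q(k_j)+o(1)\Big\}.\tag{6.1}$$
This is uniform in $k$, because $k$ may depend on $n$. In particular,
$$\mathcal M:=\mathbb E[V^n\Phi^s]\asymp n^{s/2}\|V\|_n^n,\qquad\|V\|_n\sim\sigma n^2.\tag{6.2}$$

## 7. Proof of the main theorem

Let $\mathsf S_n(k)$ be $1/n!$ times the sum of the amplitudes on $\mathbb R^d$ of all connected diagrams of type $(n,0)$, triple lines allowed, with $C_r$ on every line. We compare it first with (2.2) and then with (6.1).

### 7.1 Removal of the ultraviolet cutoff

**Lemma 7.1.** *Uniformly in $k$,*
$$(-4)^nS_n^{(s)}(k)\prod_j\hat\rho(k_j)^2-\mathsf S_n(k)=o\Big(\frac{\mathcal M}{L^d\,n!}\Big).$$

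*Proof.* *Step 1: a positive majorant.* By (3.1), the diagrams with $a=0$ contribute at most $c^n$ and may be dropped. In the others the external lines carry $C$, and the factors $\hat\rho(k_j)^2$ turn them into $C_r$.

When $b=0$, write each internal line as $C_r+(C-C_r)$. The terms with $C_r$ on all lines give $\mathsf S_n(k)$, except for its diagrams with a triple line. By (3.3), all remaining terms, including those with $b\ge1$, are bounded in modulus by a sum of positive amplitudes at $k=0$. In these, each internal line is either *soft* ($C_r$) or *hard* ($H$), and each two-valent vertex has weight $c\log n$. At least one hard line or two-valent vertex is present.

A *cluster* is a connected component of the graph formed by the internal vertices and the hard lines. It satisfies the hypotheses of Lemma 3.2, because the whole diagram is reduced and $n\ge4$. A cluster with $a$ four-valent and $b$ two-valent vertices has *order* $t=a+2b$. The clusters of order 1 are single four-valent vertices. For $t\ge2$ put
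$$U_t=\sum_{a+2b=t}\frac{(c\log n)^b}{a!\,b!}\sum_{\text{clusters}}\int_{\mathbb T^{a+b}}\ \prod_{\text{hard lines}}H^{\rm per}\prod_{\text{free half-lines}}\phi.$$
We add to $U_2$ the term $48\iint\phi(x)G(x-y)^3\phi(y)\,dx\,dy$. It accounts for the diagrams of $\mathsf S_n$ with a marked triple line.

Now pass to the torus by (3.2). A diagram is determined by its clusters and a pairing of the free half-lines. We sum over all pairings, forbidding only loops at clusters of order 1. This adds only nonnegative terms. By Wick's theorem and the exponential formula for labelled structures, the difference in the lemma is at most
$$c^n+L^{-d}\sum_{m=2}^n\frac{\mathbb E[V^{n-m}W_m\Phi^s]}{(n-m)!},\qquad\text{where}\quad\sum_mW_m\lambda^m=\exp\sum_{t\ge2}U_t\lambda^t.\tag{7.1}$$

*Step 2: the size of $U_t$.* A cluster with $2j$ free half-lines has $l=2a+b-j$ lines, and connectedness gives $j\le t+1$. Its diameter is at most $nr<1$, so we may compute on $\mathbb R^d$. By scaling and Lemma 3.2, the integral of its hard lines with one vertex fixed is at most
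$$c^tM^lr^{d(a+b-1)}=c^tM^{3-t-j}.$$
The number of such clusters is at most $2^{4t}(4t)^l$. Divided by $a!\,b!$, this is at most $c^tt^{l-a-b}\le c^tt^{t-j}$. Hölder's inequality in the remaining vertex gives
$$|U_t|\le(c\log n)^t\sum_{j=0}^{t+1}t^{t-j}M^{3-t-j}\int_{\mathbb T}\phi^{2j}.\tag{7.2}$$
By (3.4), the term added to $U_2$ also obeys this bound. We claim that
$$\|U_t\|_{2n/t}\le n^{9t/10}\qquad(2\le t\le n).\tag{7.3}$$

Let $t\ge4$. Since $4jn/t\le6n$, Minkowski's inequality gives $\|\int\phi^{2j}\|_{2n/t}\le L^d(cnM)^j$. Also $t^{t-j}n^j\le n^{t+1}$. Hence
$$\|U_t\|_{2n/t}\le(c\log n)^tL^dn^{t+1}M^{3-t}=(c\log n)^tL^dn^{(11-t)/2}\le(c\log n)^tL^dn^{7t/8}.$$

Let $t\in\{2,3\}$, so that $j\le4$. For $j\ge1$, the functional $|\phi|_{2j}$ is Lipschitz along $\mathcal H$, with a constant $\Lambda_j$. Sobolev's inequality gives $\Lambda_j\le c$ for $j\le3$. Since $|\rho*x|_\infty^2\le G(0)\|x\|^2$, it also gives $\Lambda_4^8\le cM$. By Gaussian concentration,
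$$\Big\|\int\phi^{2j}\Big\|_n\le c\,(L^dM^j+n^j\Lambda_j^{2j})\le cL^dM^j,$$
where we used $n\le M$ and $n^4\le M^3$. Thus $\|U_t\|_n\le c(\log n)^3L^dM^{3-t}$. This proves (7.3).

*Step 3: summation.* The integer $m$ has at most $2^m$ compositions. So (7.3) and Hölder's inequality give $\|W_m\|_{2n/m}\le(2n^{9/10})^m$. For $m\ge2$ we have $\frac{n-m}n+\frac m{2n}+\frac1n\le1$. Therefore the sum over $m$ in (7.1) is at most
$$\frac{\|V\|_n^n\,\|\Phi^s\|_n}{n!}\sum_{m\ge2}\Big(\frac{2n^{19/10}}{\|V\|_n}\Big)^m\le c\,L^{ds/2}n^{-1/5}\,\frac{\mathcal M}{n!},$$
by (6.2). Since $L$ grows only like $(\log n)^2$, the lemma follows. ∎

### 7.2 Passage to infinite volume

A *configuration* is a diagram of type $(n,0)$, not necessarily connected, together with positions $x_1,\dots,x_n$ and $y_1,\dots,y_s$ of its internal and external vertices. Let $\nu$ be the positive measure on configurations in $\mathbb T$ with density $\prod_{\text{lines}}G$. By Wick's theorem its total mass is $\mathcal M$.

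Put $L_0=(\log n)^{3/2}$. A configuration is *good* if its diagram is connected and its set of positions has diameter at most $5L_0$.

**Lemma 7.2.** *The configurations that are not good have $\nu$-measure $o(\mathcal M)$.*

*Proof.* *Step 1: the diameter.* Divide $\mathbb T$ into unit cubes $\Box$, and put $V_\Box=\int_\Box:\!\phi^4\!:$ and $\Phi_\Box=\int_\Box\phi$. Let $F$ and $F'$ be the sums of $V_\Box V_{\Box'}$ and of $V_\Box\Phi_{\Box'}$ over ordered pairs of cubes at distance at least $L_0$, averaged over all translates of the grid.

Evaluate these at $h/\varepsilon+w$. By (3.4), in every fixed $L^p$ we have $V_\Box=O(n^2)$ and $\Phi_\Box=O(n^{1/2})$. In each pair, one cube is at distance at least $L_0/3$ from the origin. On that cube $|\bar h|\le n^{-2}$, so $V_\Box=O(n^{4/5})$ and $\Phi_\Box=O(1)$. Hence $F=o(n^3)$ and $F'=o(n^{5/2})$ after the shift, while $\Phi=O(n^{1/2})$.

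By Wick's theorem and Proposition 6.2 with $\omega_n=0$,
$$\nu(|x_1-x_2|>\tfrac32L_0)\le\mathbb E[V^{n-2}F\Phi^s]=o(\mathcal M/n),$$
$$\nu(|x_1-y_j|>\tfrac32L_0)\le\mathbb E[V^{n-1}F'\Phi^{s-1}]=o(\mathcal M)\qquad(1\le j\le s).$$

Suppose two internal vertices are more than $3L_0$ apart. Then every other internal vertex is more than $\frac32L_0$ from one of them, so there are at least $n-2$ pairs at distance more than $\frac32L_0$. By symmetry and Markov's inequality, this event has measure at most $\binom n2(n-2)^{-1}o(\mathcal M/n)=o(\mathcal M)$. Thus the diameter exceeds $5L_0$ only on a set of measure $o(\mathcal M)$.

*Step 2: connectedness.* When $s\ge2$, the diagrams in which two external vertices are joined have measure at most $c\,\mathbb E[\Phi^2]\,\mathbb E[V^n\Phi^{s-2}]\le cL^d\mathcal M/n$, by (6.1). The other disconnected diagrams have measure at most
$$\sum_{1\le m\le n/2}\ \sum_{s'=0}^s\binom nm\binom s{s'}\,\mathbb E[V^m\Phi^{s'}]\;\mathbb E[V^{n-m}\Phi^{s-s'}].$$

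The product of the two expectations is at most $c(nL^d)^{s/2}\|V\|_{2m}^m\|V\|_n^{n-m}$. Use $\binom nm\le(en/m)^m$, Lemma 3.3 (i) and (6.2). For a small fixed $\eta>0$, the terms with $m\le\eta n$ add up to at most
$$cL^{ds/2}\mathcal M\sum_{1\le m\le\eta n}\big(cn^{-1/5}+cm/n\big)^m=O\big(L^{ds/2}n^{-1/5}\mathcal M\big).$$

For $\eta n\le m\le n/2$, apply Hölder's inequality and Lemma 6.1 (i) to both expectations. Since $\binom nm\le n^nm^{-m}(n-m)^{m-n}$, each term is at most
$$e^{o(n)}\binom nm(\sigma m^2)^m\big(\sigma(n-m)^2\big)^{n-m}\le e^{o(n)}(\sigma n^2)^n(m/n)^m\le e^{o(n)}2^{-\eta n}\mathcal M.$$
This completes the proof. ∎

*Proof of Theorem 2.1.* Let $\nu_\infty$ be the measure with density $\prod_{\text{lines}}C_r$ on connected configurations in $\mathbb R^d$ with $x_1\in[0,L)^d$. Then
$$L^dn!\,\mathsf S_n(k)=\int e^{-\mathrm i\sum k_j\cdot y_j}\,d\nu_\infty.$$
By (3.2), the total mass of $\nu_\infty$ is at most $\mathcal M$.

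Since $L_0=o(L)$, the good configurations for $\nu_\infty$ and for $\nu$ correspond bijectively. For $|x|\le5L_0$ we have $G(x)=C_r(x)(1+O(e^{-L/2}))$, and $ne^{-L/2}\to0$. So the ratio of the two densities tends to 1 uniformly on good configurations. By Lemma 7.2, these have $\nu_\infty$-measure $(1-o(1))\mathcal M$. The remaining configurations therefore have $\nu_\infty$-measure $o(\mathcal M)$.

Choose $k_j'\in(2\pi/L)\mathbb Z^d$ with $\sum k_j'=0$ and $|k_j'-k_j|\le c/L$. On good configurations, the phases for $k$ and $k'$ differ by $O(L_0/L)$. Hence
$$L^dn!\,\mathsf S_n(k)=\int e^{-\mathrm i\sum k_j'\cdot y_j}\,d\nu+o(\mathcal M)=\mathbb E\Big[V^n\prod_j\hat\phi(k_j')\Big]+o(\mathcal M).$$
Combine this with Lemma 7.1 and (6.1), noting that $\hat\rho(k_j)\to1$. We obtain, uniformly for bounded $k$,
$$S_n^{(s)}(k)=\frac{(-1)^nn^{s/2}\mathcal Z_n}{4^nL^dn!}\Big\{A^{-s/2}\prod_j\hat Q(k_j)+o(1)\Big\}.$$
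By Stirling's formula, $(n/e)^{2n}/n!\sim\Gamma(n)/2\pi$. The prefactor is therefore asymptotic to $K_d(-A)^{-n}\Gamma(n+(d+s)/2)$. ∎

## 8. Proof for the Callan–Symanzik function

In this section we prove Theorem 2.2. Put $\tau_n=(-A)^{-n}\Gamma(n+3+d/2)$.

**Lemma 8.1.** *The $n$th coefficients of $\chi$ and of $\chi\mathfrak m^{-2}$ are $o(\tau_n)$.*

*Proof.* For $\chi$ this follows from Theorem 2.1. Let $\mathbf e$ be a unit vector and set
$$f_n(z)=\frac{S_n^{(2)}(z\mathbf e,-z\mathbf e)}{K_d(-A)^{-n}\Gamma(n+1+d/2)}-\frac{\hat Q(z\mathbf e)^2}A.$$
In a connected diagram, $|y_1-y_2|$ is at most the total length of the lines. By the weighted form of (3.1), $f_n$ is therefore holomorphic and bounded by $c^n$ on $\{|z|\le1/4\}$. By Theorem 2.1, $f_n\to0$ uniformly on the real diameter.

In each half-disc, the harmonic measure of the arc seen from $z$ is $O(|z|)$. The two-constants theorem shows that $f_n\to0$ uniformly on $\{|z|=1/n\}$. By Cauchy's estimate, $f_n''(0)=o(n^2)$. This proves the claim, because $\chi\mathfrak m^{-2}=-\frac12\partial_z^2S^{(2)}(z\mathbf e,-z\mathbf e)|_{z=0}$. ∎

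The rest is the calculus of factorially divergent series, as in [Be, BR]. By log-convexity of $\Gamma$, we have $\sum_{i=1}^m|\tau_i\tau_{m+1-i}|\le c|\tau_m|$, and the terms with $2\le i\le m-1$ add up to $O(|\tau_{m-1}|)$. By induction, for $0\le q<n$,
$$\sum_{\substack{i_0+\dots+i_q=n\\ i_0,\dots,i_q\ge1}}|\tau_{i_0}\cdots\tau_{i_q}|\le c^q|\tau_{n-q}|\le(c/n)^q|\tau_n|.\tag{8.1}$$
For fixed $q$, the terms with two or more indices greater than 1 add up to $o(\tau_{n-q})$.

We use the following consequence of (8.1). Substitute series with no constant term and with coefficients $O(\tau_n)$ into a function analytic at $0$. Then, up to $O(\tau_n/n)$, only the linear part of the function contributes to the $n$th coefficient. The same holds with $n\tau_n$ in place of $\tau_n$.

*Proof of Theorem 2.2.* Let
$$\psi=g_R/g=1-9Bg+\cdots,\qquad\Theta=\log(\hat g/g_R)=(d-4)\log\mathfrak m-\log\psi.$$
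By Theorem 2.1 with $s=4$, Lemma 8.1 and the preceding remark,
$$\psi_n\sim\alpha\tau_n,\qquad\Theta_n\sim-\alpha\tau_n,\qquad\text{where }\alpha=\frac{K_dI_1^4}{6A^3}.$$

Write $\Theta=\sum_n\tilde\Theta_ng_R^n$. Lagrange's inversion formula gives
$$\tilde\Theta_n=\frac1n[g^{n-1}]\,\Theta'\psi^{-n}=\sum_{q=0}^{n-1}\binom{-n}q\sum_{\substack{i_0+\dots+i_q=n\\ i_0,\dots,i_q\ge1}}\frac{i_0}n\,\Theta_{i_0}\psi_{i_1}\cdots\psi_{i_q}.$$
Since $|\binom{-n}q|\le(2n)^q/q!$, (8.1) bounds the $q$th term by $c^{q+1}|\tau_n|/q!$. For fixed $q$, the inner sum is $\Theta_{n-q}\psi_1^q+o(\tau_{n-q})$, and $\tau_{n-q}/\tau_n\sim(-A/n)^q$. By dominated convergence,
$$\frac{\tilde\Theta_n}{\tau_n}\longrightarrow-\alpha\sum_{q\ge0}\frac{(A\psi_1)^q}{q!}=-\alpha e^{-9AB}.$$

Finally, $\log\hat g=\log g_R+\Theta$ implies
$$\beta=-(4-d)\,g_R\Big(1+\sum_nn\tilde\Theta_ng_R^n\Big)^{-1}.$$
Hence $\beta_n\sim(4-d)(n-1)\tilde\Theta_{n-1}\sim(4-d)A\alpha e^{-9AB}\tau_n$, as claimed. ∎
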